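\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\un}{\mathbf{1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\title[Kinetic Fokker-Planck equations in bounded domains]{Null-controllability of kinetic Fokker-Planck equations in bounded domains}
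\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kinetic Fokker-Planck equations, such as the Kolmogorov and Kramers-Fokker-Planck equations, are considered in a bounded spatial domain whose wall absorbs the particles. When the wall and the coefficients are analytic, we prove that these hypoelliptic equations are null-controllable in any positive time from any set of positive measure in time, position and velocity. This condition is also necessary. In particular, a bounded control set suffices although the velocities are unbounded. We also prove that the cost of fast controls is $\exp(T^{-3+o(1)})$ whenever the control region avoids an open set of positions. The main difficulty comes from the grazing part of the boundary, where solutions are not smooth. We show that the kinetic dilations of a solution about a boundary point continue holomorphically to sectors of arbitrarily large angle. Smallness can then be propagated almost up to the wall, with a loss which is absorbed by a Lebeau-Robbiano iteration with polynomial time steps.
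\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Null-controllability of hypoelliptic equations in the presence of a wall}

Let $\Omega\subset\R^d$, $d\geq1$, be a bounded connected open set with outer unit normal $n$, and let $\cO=\Omega\times\R^d$. This work is concerned with the kinetic equation
\begin{equation}\label{syst}
\left\{\begin{array}{ll}
(\partial_t+P)f=u\un_{\cC}, & (t,x,v)\in(0,T)\times\cO,\\
f=0, & x\in\partial\Omega,\ v\cdot n(x)<0,\\
f|_{t=0}=f_0\in L^2(\cO),&
\end{array}\right.
\end{equation}
where the control $u$ acts on a measurable set $\cC\subset(0,T)\times\cO$, and
\begin{equation}\label{defP}
P=v\cdot\nabla_x-A(x):\nabla_v^2+b(x,v)\cdot\nabla_v+V(x,v).
\end{equation}
The boundary condition means that the particles which hit the wall are removed. The norm of $L^2(\cO)$ is denoted by $\|\cdot\|$.

\begin{definition}[Null-controllability]
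Equation \eqref{syst} is \emph{null-controllable from $\cC$} if every $f_0\in L^2(\cO)$ admits a control $u\in L^2(\cC)$ for which the mild solution vanishes at time $T$.
\end{definition}

By duality, this property follows from an estimate for the adjoint equation, which has the same form after the change $v\mapsto-v$. We use the $L^1$ version of this estimate.

\begin{definition}[Observability]
The semigroup $(e^{-tP})_{t\geq0}$ associated with \eqref{syst} is \emph{observable from $\cC$} if there is $C>0$ such that
\begin{equation}\label{obs}
\forall g\in L^2(\cO),\quad \|e^{-TP}g\|\leq C\int_{\cC}|e^{-tP}g|\,dt\,dx\,dv.
\end{equation}
\end{definition}

The heat equation in a smooth bounded domain is null-controllable in any time from any non-empty open set \cite{LR,FI}, and even from any space-time set of positive measure \cite{AEWZ}. The latter result extends to parabolic equations with analytic coefficients \cite{EMZ}. Beauchard and Pravda-Starov \cite{BP} single out as a central problem the question of how much of the parabolic theory survives for hypoelliptic equations.

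On the whole space, they treat all hypoelliptic Ornstein-Uhlenbeck operators and all accretive quadratic operators with zero singular space, extending the results of \cite{LM,Zh} on the Kolmogorov equation. Their control regions contain a ball of fixed radius within a fixed distance of every point. This assumption was later relaxed to thickness \cite{BJP,Al,BEP}, which is the necessary and sufficient condition for the heat equation \cite{EV,WWZZ}. A bounded region never controls the Kolmogorov equation on the whole space \cite{BEP}.

When the position is periodic and the velocity is bounded, the answer depends on the transport term and on the boundary conditions in velocity. Null-controllability may hold from any open set, require a minimal time, or fail in any time \cite{Be,BHHR,Ko}.

These works use Fourier or Hermite expansions in the position variable, and none of them has a wall. A wall rules out these expansions. It also changes the regularity of solutions, which are in general only H\"older continuous at the grazing set $\{x\in\partial\Omega,\ v\cdot n(x)=0\}$, see \cite{HJV,Zhu,KW}. To our knowledge, null-controllability of \eqref{syst} from an arbitrary open set was not known, even for the Kolmogorov equation on an interval.

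We prove that, in the analytic setting, equation \eqref{syst} has exactly the same control sets as the heat equation: the sets of positive measure. There is no minimal time, no geometric control condition and no convexity assumption, and the operator need not be quadratic.

\subsection{Miscellaneous facts about kinetic Fokker-Planck operators}

The following assumption is in force throughout.

\medskip
\noindent\textbf{(H)} \emph{The boundary of $\Omega$ is real-analytic. The coefficients $A,b,V$ are real, and analytic in $x$ near $\overline\Omega$. The matrix $A(x)$ is symmetric positive definite. In the variable $v$, $b$ is a polynomial of degree at most $1$, and $V$ is a polynomial of degree at most $2$ which is bounded from below on $\cO$.}
\medskip

It is satisfied by the Kolmogorov operator $v\cdot\nabla_x-\Delta_v$, and by the Kramers-Fokker-Planck operator
$$v\cdot\nabla_x-\nabla\Phi(x)\cdot\nabla_v-\Delta_v+\tfrac14|v|^2$$
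with any analytic potential $\Phi$. Variable temperatures, frictions and magnetic fields are also allowed. After a dilation of $(x,v)$ and the addition of a constant to $V$, we may and do assume that
$$\overline\Omega\subset B(0,1),\qquad V\geq\tfrac12\dv_vb .$$

We now specify the meaning of the boundary condition. For a smooth bounded open set $D$, let
$$\Sigma_D=\{(x,v):x\in\partial D,\ v\cdot n(x)\geq0\},\qquad Y=\partial_s+v\cdot\nabla_x,$$
where $s$ is the time variable. Let $G=G_0+\dv_vG_1$, and assume that $g,\nabla_vg,G_0,G_1$ are square integrable on bounded subsets of $(0,S)\times D\times\R^d$. We call $g$ an \emph{absorbed solution} of $Yg=G$, $g(0)=g_0$, if the extensions by zero satisfy
$$Yg=G+\delta_{s=0}\otimes g_0\quad\text{in }\mathcal D'\big((-\infty,S)\times(\R^{2d}\setminus\Sigma_D)\big).$$
The diffusion and the lower order terms of an equation are included in $G$. The following standard facts (compare \cite{Mis,Zhu}) are proved in Section~\ref{appweak}.

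\begin{proposition}\label{wp}
\emph{(i)} For $f_0\in L^2(\cO)$, the equation $(\partial_t+P)f=0$, $f(0)=f_0$, has a unique absorbed solution with $f,\nabla_vf\in L^2((0,S)\times\cO)$ for all $S$. This defines a strongly continuous contraction semigroup $f(t)=e^{-tP}f_0$.

\emph{(ii)} After the change $v\mapsto-v$, the adjoint semigroup is associated in the same way with an operator $P^\sharp$ satisfying \emph{(H)}.

\emph{(iii)} Let $\phi(t,x,v)$ be smooth, real, and independent of $(x,v)$ for large $|v|$. Then $g=e^{-\phi}f$ satisfies, for $0\leq t_1\leq t_2$,
\begin{equation}\label{davies}
\|g(t_2)\|^2+2\int_{t_1}^{t_2}\!\!\int_{\cO}\big(A\nabla_vg\cdot\nabla_v\bar g+q_\phi|g|^2\big)\leq\|g(t_1)\|^2,
\end{equation}
where $q_\phi=Y\phi-A\nabla_v\phi\cdot\nabla_v\phi+b\cdot\nabla_v\phi$.
\end{proposition}

\subsection{Statements of the main results}

\subsubsection{Null-controllability and observability}

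Our main result is a complete description of the control sets.

\begin{theorem}\label{thmcontrol}
Assume \emph{(H)}. Let $T>0$ and let $\cC\subset(0,T)\times\cO$ be measurable. Equation \eqref{syst} is null-controllable from $\cC$ if and only if $\cC$ has positive Lebesgue measure. In that case, the control can be chosen bounded and compactly supported.
\end{theorem}

For instance, it is enough to act during an arbitrarily short time on an arbitrarily small ball of the phase space. The dual statement is the following.

\begin{theorem}\label{thmobs}
Assume \emph{(H)}. The estimate \eqref{obs} holds for every $T>0$ and every measurable set $\cC\subset(0,T)\times\cO$ of positive measure.
\end{theorem}

\subsubsection{Cost of fast controls}

For a measurable set $\omega\subset\cO$, let $C_T(\omega)$ be the smallest constant such that every $f_0$ is driven to zero from $\cC=(0,T)\times\omega$ by a control with $\|u\|_{L^2(\cC)}\leq C_T(\omega)\|f_0\|$.

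\begin{theorem}\label{thmcost}
Assume \emph{(H)} and $|\omega|>0$. For every $\kappa>0$, we have $C_T(\omega)\leq\exp(T^{-3-\kappa})$ when $T$ is small enough. If $\omega$ does not meet $B\times\R^d$ for some ball $B\subset\Omega$, then $C_T(\omega)\geq\exp(cT^{-3})$ for some $c>0$ and all small $T$.
\end{theorem}

The exponent $3$ is the one in the upper bound of \cite{BP} for the Kolmogorov equation on the whole space.

\subsubsection{Fokker-Planck equations posed in weighted $L^2$-spaces}

\begin{corollary}\label{corweight}
Let $\partial\Omega$ be analytic, and let $F$ be a real vector field, analytic near $\overline\Omega$. The equation
$$\partial_tf+v\cdot\nabla_xf+F(x)\cdot\nabla_vf-\dv_v(\nabla_vf+vf)=u\un_{\cC},$$
with the absorbing boundary condition, is null-controllable from any set $\cC$ of positive measure, both in $L^2(\cO)$ and in $L^2(\cO,e^{|v|^2/2}dx\,dv)$.
\end{corollary}

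Indeed, this operator satisfies (H), and so does its conjugate by $e^{|v|^2/4}$, for which $b=F$ and $V=\frac14|v|^2-\frac12F\cdot v-\frac d2$.

Our proofs use the analyticity of the wall and the absorption in an essential way. They say nothing about walls that are merely smooth, about reflection boundary conditions, or about boundary controls.

\subsubsection{Outline of the work}

Section~\ref{secLR} reduces observability to an estimate on a short time interval of length $4h$. The natural scales on such an interval are $h^{-1}$ for the velocities and $\exp(h^{-3})$ for the constants.

Section~\ref{secan} establishes the analytic regularity of solutions. Since fast particles leave a bounded domain, the transport term produces a damping of order $|v|^4$ in suitable weighted spaces. This damping absorbs the errors created by complex changes of variables. The key result is Proposition~\ref{ext}\,(iii): in coordinates centered at a boundary point, $\sigma\mapsto f(t,\sigma^3x,\sigma v)$ continues to sectors of arbitrarily large angle.

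In Section~\ref{secproof}, this is used to propagate smallness from the control set to all bounded-scale velocities $|v|\leq20/h$, outside a thin layer along the wall. The H\"older exponent is $h^\kappa$, with $\kappa>0$ arbitrarily small. Inside the layer, the solution is dissipated. Section~\ref{seccost} deals with the cost. The appendix (Section~\ref{app}) contains the facts on weak solutions and the proof of the iteration.

Several ideas are borrowed. Deducing observability from analyticity, the inequality of Vessella \cite{Ve} and a telescoping series is the strategy of \cite{AEWZ,EMZ}, which builds on \cite{Mi,PW}. Obtaining analyticity by inserting parameters in the equation is a classical device \cite{An}, related to complex scaling \cite{AC}. The shrinking radius in the proof of Proposition~\ref{deform} is Ovsyannikov's device, and \eqref{davies} is an estimate of Davies-Gaffney type. The continuation to large angles and the treatment of the boundary layer are the new ingredients.

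\section{Lebeau-Robbiano method with polynomial time steps}\label{secLR}

The following statement plays the role of the abstract observability theorem of \cite{BP}.

\begin{theorem}\label{iter}
Let $(\mathcal T(t))_{t\geq0}$ be a strongly continuous contraction semigroup on $L^2(\cO)$, and let $\cK\subset\cO$ be compact. Assume that there is $c>0$ with the following property. For all $\gamma,\kappa>0$, all small enough $h>0$, all measurable $E\subset[2h,4h]\times\cK$ with $|E|\geq\gamma h$, and all $g\in L^2(\cO)$,
\begin{equation}\label{onestep}
\|\mathcal T(4h)g\|\leq e^{-c/h^3}\|g\|+\exp(h^{-3-\kappa})\int_E|\mathcal T(t)g|.
\end{equation}
Then the semigroup is observable from any set $\cC\subset(0,T)\times\cK$ of positive measure. If $\cC=(0,T)\times\omega$ with $\omega\subset\cK$ fixed, then for every $\kappa>0$ the observability constant is at most $\exp(T^{-3-\kappa})$ for small $T$.
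\end{theorem}

The loss in \eqref{onestep} is much larger than the gain, so that the usual geometric time steps cannot be used. With polynomial steps, each loss is compensated by the sum of many previous gains. Non-geometric steps already appear in \cite{DM}. The proof is given in Section~\ref{appiter}.

\section{Analytic regularizing properties}\label{secan}

From now on, $h>0$ is small, and $C,c$ denote positive constants independent of $h$ and of the solution. We fix a smooth nonincreasing function $\zeta$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\subsection{Weighted estimates for complex coefficients}

Let $D\subset B(0,1)$ be a smooth open set, $0<S\leq5h$, and
$$m=(|v|^2+h^{-2})^{1/2}.$$
On $(0,S)\times D\times\R^d$, we consider operators
$$\cL=Y-\tilde A(s,x):\nabla_v^2+\tilde b(s,x,v)\cdot\nabla_v+\tilde V(s,x,v)$$
with complex coefficients such that
\begin{equation}\label{class}
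\re(\tilde A\xi\cdot\bar\xi)\geq\nu|\xi|^2\ \ (\xi\in\C^d),\quad|\tilde A|\leq\nu^{-1},\quad|\tilde b|\leq\delta m^2,\quad|\tilde V|\leq\delta m^4 .
\end{equation}
Let $\psi_+\equiv2$. Let $\psi_-$ be smooth with $\psi_-(0)=2$, $|\psi_-|\leq2$, $|\psi_-'|\leq\frac14$, and $\psi_-=-2$ on $[20,\infty)$. For $0<\eps<1$, set
$$\phi_\pm=\eps\big(m^2\,v\cdot x+m^3\psi_\pm(sm)+sh^{-4}\big).$$
Since $m^2|v|^2+h^{-4}\geq\frac34m^4$ and $m^3\leq\sqrt2(|v|^3+h^{-3})$, we have
\begin{equation}\label{weights}
\begin{gathered}
Y\phi_\pm\geq\tfrac\eps2m^4,\qquad|\nabla_v\phi_\pm|\leq C\eps m^2,\qquad\phi_-\leq\phi_+,\\
2\eps m^3\leq2\phi_+\leq9\eps|v|^3+Ch^{-3}.
\end{gathered}
\end{equation}
For $\phi=\phi_\pm$, let $\cH_\phi$ be the Hilbert space with norm
$$\|g\|_{\cH_\phi}^2=\int_0^S\!\!\int_{D\times\R^d}\big(|\nabla_vg|^2+m^4|g|^2\big)e^{-2\phi},$$
and let $\cH_\phi'$ be its dual for the pairing of $L^2(e^{-2\phi})$. For sequences $g=(g_k)_{k\geq0}$ we use the same notation, with a sum over $k$ and with $m^4+k/h$ in place of $m^4$.

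\begin{lemma}\label{solve}
For every $\nu\in(0,1)$ there are $\eps,\delta,C>0$ such that the following holds for small $h$ and $\phi=\phi_\pm$.

\emph{(i)} Under \eqref{class}, the problem $\cL g=G$, $g(0)=g^{\rm in}$, has a unique absorbed solution in $\cH_\phi$ whenever the right-hand side below is finite, and
$$\sup_s\|e^{-\phi}g(s)\|_{L^2}+\|g\|_{\cH_\phi}\leq C\big(\|e^{-\phi(0)}g^{\rm in}\|_{L^2}+\|G\|_{\cH_\phi'}\big).$$

\emph{(ii)} The same is true for the system
\begin{equation}\label{chain}
\cL g_k+\frac khg_k+(k+1)\Lambda(s,x)g_{k+1}=G_k,\qquad k\geq0,
\end{equation}
if $|\Lambda|\leq1/(2h)$.

\emph{(iii)} If the coefficients and $G$ depend holomorphically on parameters and satisfy these bounds, then the solution depends holomorphically on the parameters in $\cH_\phi$.
\end{lemma}

\begin{proof}
Set $u=e^{-\phi}g$. The form associated with $e^{-\phi}\cL e^\phi-Y$ is
\begin{multline*}
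\mathfrak a(u,u)=\iint\tilde A(\nabla_vu+u\nabla_v\phi)\cdot\overline{(\nabla_vu-u\nabla_v\phi)}\\
+\tilde b\cdot(\nabla_vu+u\nabla_v\phi)\bar u+(\tilde V+Y\phi)|u|^2.
\end{multline*}
By \eqref{class} and \eqref{weights}, it is continuous and
$$\re\mathfrak a(u,u)\geq\iint\frac\nu2|\nabla_vu|^2+\Big(\frac\eps2-C_\nu(\eps^2+\delta)\Big)m^4|u|^2 .$$
It is therefore coercive if we take first $\eps$ and then $\delta$ small. In case (ii), the form remains coercive for small $h$, since
$$|\Lambda|\sum_k(k+1)|u_k||u_{k+1}|\leq\sum_k\Big(\frac k{2h}+\frac{h^3m^4}4\Big)|u_k|^2.$$
Existence follows from Lemma~\ref{lions}. The estimate and uniqueness follow from Lemma~\ref{energy}, applied to $\zeta(|v|/R)u_k$, by letting $R\to\infty$ and summing over $k$.

For (iii), write the operator as $Y+L_z$, where $L_z:\cH_\phi\to\cH_\phi'$ is holomorphic. Let $\mathcal R_z:\cH_\phi'\to\cH_\phi$ be the solution operator with zero initial datum. By uniqueness, $\mathcal R_z=\mathcal R_{z_0}(1+(L_z-L_{z_0})\mathcal R_{z_0})^{-1}$ near $z_0$, so $\mathcal R_z$ is holomorphic. A fixed initial datum is handled by subtracting the solution at $z_0$.
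\end{proof}

\subsection{Decay in velocity and analyticity in time}

In the rest of this section, $f(t)=e^{-tP}f_0$ with $\|f_0\|\leq1$.

\begin{proposition}\label{global}
There are $c_1,C>0$ such that, for small $h$, for $h\leq t\leq5h$ and for $k\geq0$,
\begin{gather}
\|f(t)\|_{L^2(|v|\geq20/h)}\leq e^{-c_1/h^3},\label{decay}\\
\int_{\cO}\big(|\partial_t^kf(t)|^2+|\nabla_v\partial_t^kf(t)|^2\big)e^{-C|v|^3}\leq k!^2(C/h)^{2k}e^{C/h^3}.\label{timean}
\end{gather}
\end{proposition}

\begin{proof}
We use Lemma~\ref{solve} with $D=\Omega$ and $S=5h$. For small $h$, the operator $\partial_t+P$ satisfies \eqref{class}. Since $\phi_-(0)\geq0$, the datum $f_0$ generates a solution in $\cH_{\phi_-}\subset\cH_{\phi_+}$, which is $f$ by uniqueness in $\cH_{\phi_+}$. For $h\leq t\leq5h$ and $|v|\geq20/h$, we have $\phi_-\leq-\eps m^3+5\eps h^{-3}\leq-\eps h^{-3}$. This gives \eqref{decay}.

Next, let $\chi$ be smooth, with $\chi=0$ near $0$ and $\chi=1$ on $[1,\infty)$. For small real $z$, set
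$$\tau(s)=s+zh\chi(s/h),\qquad g^z(s,x,v)=f\big(\tau(s),x,v/\tau'(s)\big).$$
Then $g^z\in\cH_{\phi_+}$ is an absorbed solution of $\cL g^z=0$, $g^z(0)=f_0$, with
$$\tilde A=\tau'^3A,\qquad\tilde b=\tau'^2b(x,v/\tau')+\frac{\tau''}{\tau'}v,\qquad\tilde V=\tau'V(x,v/\tau').$$
These coefficients are holomorphic in $z$, and $|\tilde b|\leq C(h+|z|)m^2$, $|\tilde V|\leq Ch^2m^4$. Hence \eqref{class} holds on a complex disc $|z|<c$. By Lemma~\ref{solve}, $z\mapsto g^z$ extends to this disc as a bounded holomorphic function with values in $\cH_{\phi_+}$.

For $s\geq h$ and real $z$, we have $g^z(s)=f(s+zh)$. The Cauchy estimates at $z=0$ and \eqref{weights} give \eqref{timean} in the mean over $t\in(h,5h)$. The Sobolev inequality in $t$ then gives it for every $t$.
\end{proof}

In particular, the Taylor coefficients $a_k=\partial_t^kf(t)/k!$ at a given time solve the stationary system
\begin{equation}\label{taylor}
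Pa_k+(k+1)a_{k+1}=0,\qquad k\geq0,
\end{equation}
with the absorbing condition. This system singles out no direction in the complex time plane. This is what will allow rotations by large angles.

\subsection{Local complex deformations}

Let $r(x)=\operatorname{dist}(x,\partial\Omega)$, which is analytic in a collar $\{0\leq r<r_*\}$, and let $p=v\cdot\nabla r(x)$ in this collar. We use two kinds of charts.

An \emph{interior chart} is a translation sending a point of $\Omega$ to the origin. We then set $U=B(0,1)$.

A \emph{boundary chart} is a system of analytic normal coordinates centered at a point of $\partial\Omega$, the velocities being transformed by the differential of the chart. We still denote the coordinates by $(x,v)$. Thus $\Omega$ is given by $x_d>0$, and $x_d=r$, $v_d=p$. We then set $U=B(0,1)\cap\{x_d>0\}$.

The boundary charts are taken from a finite atlas, up to tangential translations. All the constants below are therefore uniform when the center ranges over $\partial\Omega$, or over a compact subset of $\Omega$.

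In a chart, $P$ keeps the form \eqref{defP} with analytic coefficients, but $b$ may have degree $2$ in $v$. For $\sigma>0$, let $\cS_\sigma a(x,v)=a(\sigma^3x,\sigma v)$. Then $P_\sigma\cS_\sigma=\sigma^2\cS_\sigma P$, where
$$P_\sigma=v\cdot\nabla_x-A(\sigma^3x):\nabla_v^2+\sigma b(\sigma^3x,\sigma v)\cdot\nabla_v+\sigma^2V(\sigma^3x,\sigma v).$$
This operator also makes sense for small complex $\sigma$, and its coefficients are holomorphic in $x\in\C^d$, $|x|<2$.

Fix $\nu$ such that $2\nu\leq A(0)\leq1/(2\nu)$ in all the charts, and let $\eps,\delta$ be given by Lemma~\ref{solve}. Let $\cX_\rho$ be the space of sequences $a=(a_k)_{k\geq0}$ with finite norm
$$\|a\|_\rho^2=\sum_{k\geq0}\rho^{2k}\int_{U\times\R^d}\big(|a_k|^2+|\nabla_va_k|^2\big)e^{-\eps|v|^3}.$$
We call $a$ a \emph{$\sigma$-solution} if
$$P_\sigma a_k+\sigma^2(k+1)a_{k+1}=0\quad\text{in }U\times\R^d,\qquad k\geq0.$$
In a boundary chart, we require moreover that the extensions by zero to $x_d<0$ satisfy these equations in $(B(0,1)\times\R^d)\setminus\{x_d=0,\ v_d\leq0\}$.

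\begin{proposition}\label{deform}
There are $\sigma_0,\eta,C>0$ with the following property. Let $\sigma\in\C$ with $|\sigma|\leq\sigma_0$, let $\rho>0$ be small, and let $a\in\cX_\rho$ be a $\sigma$-solution. Then the map
$$(\alpha,\beta,x',v')\longmapsto a\Big(\frac{\alpha x}{27}+x',\frac{\beta v}3+v'\Big),$$
defined for real parameters, extends holomorphically to
$$|\alpha-1|<\eta,\quad|\beta-1|<\eta,\quad|x'|<\eta,\quad|v'|<\eta/\rho,$$
with values in $\cX_{\rho/6}$ and with norm at most $e^{C/\rho^3}\|a\|_\rho$. Here $x',v'\in\C^d$ in an interior chart, and $x',v'\in\C^{d-1}\times\{0\}$ in a boundary chart.
\end{proposition}

\begin{proof}
In this proof $h=\rho/24$, and $s\in(0,h)$ is an artificial time variable.

\smallskip\noindent\emph{Step 1: The deformed system.}
Let $\chi(s,x)$ be a fixed smooth function of $(s/h,x)$ such that $\chi=0$ if $s\leq h/4$ or $|x|\geq1/2$, and $\chi=1$ if $s\geq h/2$ and $|x|\leq1/4$. Let $z=(z_0,z_1,z_2,z_3)$ be small, where $z_0,z_3$ are scalars and $z_1,z_2$ are vectors, tangential in a boundary chart. Set
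$$X=x+\chi\cdot\Big(z_0x+z_1+\frac shz_2\Big),\qquad\mu=1+z_3\chi,\qquad W=\mu\,YX.$$
The matrix $J=D_vW=\mu D_xX$ does not depend on $v$. Since $|Y\chi|\leq Cm$ and $|Y^2\chi|\leq Cm^2$, we have
\begin{equation}\label{small}
|J-I|\leq C|z|,\qquad|W-v|\leq C|z|m,\qquad|YW|\leq C|z|m^2 .
\end{equation}
For real $z$, the map $(s,x,v)\mapsto(s,X,W)$ is a diffeomorphism, equal to the identity for $s\leq h/4$ and for $|x|\geq1/2$. In a boundary chart, $X_d=(1+z_0\chi)x_d$, and $W_d=\mu(1+z_0\chi)v_d$ when $x_d=0$. The half-ball and the absorbing condition are thus preserved.

Let $\varrho(s)=\frac\rho2e^{-s/h}$, so that $\rho/6\leq\varrho\leq\rho/2$. For real $z$, define
$$g^z_k(s,x,v)=\varrho(s)^ka_k(X,W).$$
The chain rule gives
$$Y[a_k(X,W)]=\mu^{-1}W\cdot(\nabla_xa_k)(X,W)+YW\cdot(\nabla_va_k)(X,W).$$
Hence $g^z$ solves \eqref{chain} with $G=0$, with $\Lambda_z=\sigma^2/(\mu\varrho)$, and with the operator $\cL_z$ whose coefficients are
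\begin{gather*}
\tilde A=\mu^{-1}J^{-1}A(\sigma^3X)J^{-T},\qquad\tilde V=\mu^{-1}\sigma^2V(\sigma^3X,\sigma W),\\
\tilde b=J^{-1}\big(\mu^{-1}\sigma b(\sigma^3X,\sigma W)-YW\big).
\end{gather*}
These coefficients are holomorphic in $z$. By \eqref{small}, they satisfy \eqref{class} and $|\Lambda_z|\leq1/(2h)$ when $|\sigma|\leq\sigma_0$ and $z$ lies in a complex polydisc of radius $\eta_1$, provided $\sigma_0$ and $\eta_1$ are small constants.

\smallskip\noindent\emph{Step 2: Holomorphic extension.}
Let $D$ be a smooth open set with $U\cap B(0,3/4)\subset D\subset U$. For real $z$ we have $|W|^3\leq\frac32m^3$, hence $m^4e^{-2\phi_+}\leq Ce^{-\eps|W|^3}$. Since also $(k+1)\varrho^{2k}\leq\rho^{2k}$, it follows that $g^z\in\cH_{\phi_+}$ with norm at most $C\|a\|_\rho$.

The difference $g^z-g^0$ vanishes for $s\leq h/4$ and for $|x|\geq1/2$. It is therefore the absorbed solution on $D$, with zero initial datum, of the system \eqref{chain} for $(\cL_z,\Lambda_z)$ with source
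$$G_k=(\cL_0-\cL_z)g^0_k+(k+1)(\Lambda_0-\Lambda_z)g^0_{k+1}.$$
The transport terms cancel in $\cL_0-\cL_z$. This source is thus holomorphic on the polydisc with values in $\cH_{\phi_+}'$, and bounded by $C\|a\|_\rho$. By Lemma~\ref{solve}, $z\mapsto g^z\in\cH_{\phi_+}$ extends holomorphically to the polydisc, with norm at most $C\|a\|_\rho$.

\smallskip\noindent\emph{Step 3: Restriction to one value of $s$.}
Let $\mathcal Z$ be the space of sequences of functions on $(U\cap B(0,1/4))\times\R^d$ with squared norm $\sum_k\int(|g_k|^2+|\nabla_vg_k|^2)e^{-9\eps|v|^3}$. Expand $g^z=\sum_jg^{(j)}z^j$ over multi-indices $j$. By \eqref{weights} and the Cauchy estimates,
$$\frac2h\int_{h/2}^h\sum_j(\eta_1/2)^{|j|}\|g^{(j)}(s)\|_{\mathcal Z}\,ds\leq e^{C/h^3}\|a\|_\rho .$$
We can therefore choose $s_1\in(h/2,h)$ with two properties. First, the integrand at $s_1$ is at most $e^{C/h^3}\|a\|_\rho$. Second, the series $\sum_jg^{(j)}(s_1)z^j$ equals $(\varrho(s_1)^ka_k(X,W))_k$ for all small rational $z$, hence by continuity for all small real $z$.

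For $s=s_1$ and $|x|<1/4$, we have $(X,W)=(\alpha x+x',\beta v+v')$ with
$$\alpha=1+z_0,\quad\beta=(1+z_0)(1+z_3),\quad x'=z_1+\frac{s_1}hz_2,\quad hv'=(1+z_3)z_2.$$
This change of parameters preserves real points, and it is biholomorphic near $z=0$, uniformly in $s_1/h$. It remains to replace $(x,v)$ by $(x/27,v/3)$. This turns the weight $e^{-9\eps|v|^3}$ into $e^{-\eps|v|^3/3}\geq e^{-\eps|v|^3}$. As $\varrho(s_1)\geq\rho/6$, the result follows.
\end{proof}

\subsection{Holomorphic extensions of solutions}

\begin{proposition}\label{ext}
Let $R\geq1$ and $\Theta>0$. For small $h$ and $2h\leq t\leq4h$, the following extensions exist and are bounded by $e^{C/h^3}$. The constants may depend on $R$ and $\Theta$, and in \emph{(i)} on the compact set.

\emph{(i)} For $x_0$ in a compact subset of $\Omega$, the function $f(t+\tau,x,v)$ extends holomorphically to $|\tau|<ch$, $|x-x_0|<c$, $|v|<2R/h$.

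\emph{(ii)} In a boundary chart, for every real tangential unit vector $e$, the map $\xi\mapsto f(t,x,v+\xi e)$ extends holomorphically to the disc $|\xi|<2R/h$, with values in $L^2(r_0U\times\{|v|<R/h\})$. Here $r_0>0$ is independent of $R$ and $\Theta$.

\emph{(iii)} In a boundary chart, the map $\sigma\mapsto\sigma^{2d}f(t,\sigma^3x,\sigma v)$ extends holomorphically to the sector
$$|\arg\sigma|<\Theta,\qquad0<|\sigma|<\sigma_\Theta$$
of the Riemann surface of the logarithm, with values in $L^2(U\times\{|v|<R/h\})$. Here $\sigma_\Theta>0$ is independent of $h$, and $\sigma_\Theta^3\leq r_0$.
\end{proposition}

\begin{proof}
Write $a_k=\partial_t^kf(t)/k!$ in the chart, and let $a^0=\cS_{\sigma_0}a$. We decrease $\sigma_0$ so that the dilated weight $e^{-\eps|v|^3/\sigma_0^3}$ is smaller than the weight of \eqref{timean} read in the chart. By \eqref{timean} and \eqref{taylor}, $a^0$ is then a $\sigma_0$-solution with $\|a^0\|_\rho\leq e^{C/h^3}$ for all $\rho\leq ch$.

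Apply Proposition~\ref{deform} with $\alpha=\beta=1$ and $\rho=c_Rh$, where $c_R$ is so small that $\sigma_0\eta/\rho\geq4R/h$. In a boundary chart, the component $k=0$ gives (ii), with $r_0=\sigma_0^3/27$.

In an interior chart, we sum the Taylor series in time. We find that the translates of $f(t+\tau)$ by $(x',v')$ depend holomorphically on $(\tau,x',v')$, with values in $L^2$ of a fixed ball. Derivatives with respect to $(x',v')$ coincide with derivatives with respect to $(x,v)$. The Cauchy estimates and the Sobolev embedding thus allow us to evaluate at the center of the ball. This gives (i).

We now prove (iii). Let $\tilde a\in\cX_\rho$ be any $\sigma$-solution with $\sigma\in\C$, $|\sigma|\leq\sigma_0$. Proposition~\ref{deform}, with $\alpha=(3\lambda)^3$, $\beta=3\lambda$ and $x'=v'=0$, extends $\lambda\mapsto\cS_\lambda\tilde a$ to a fixed disc $\Delta$ centered at $1/3$.

For real $0<\tau\leq1$, the operator $\cS_\tau$ has norm at most $\tau^{-2d}$ on $\cX_{\rho/6}$. Hence $\lambda\mapsto\cS_\tau\cS_{\lambda/\tau}\tilde a$ is an extension to the disc $\tau\Delta$. Two such extensions agree on the intersection of their discs, since they agree on its real points. We obtain, for a constant $\theta_0>0$, a holomorphic extension such that
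\begin{equation}\label{smallangle}
\|\cS_\lambda\tilde a\|_{\rho/6}\leq|\lambda|^{-2d}e^{C/\rho^3}\|\tilde a\|_\rho,\qquad|\arg\lambda|<2\theta_0,\quad0<|\lambda|<\tfrac13 .
\end{equation}
It satisfies $\cS_{\tau\lambda}\tilde a=\cS_\tau\cS_\lambda\tilde a$ for $0<\tau\leq1$. Moreover, \emph{$\cS_\lambda\tilde a$ is a $\sigma\lambda$-solution}. Indeed, the weak formulation against a fixed test function is holomorphic in $\lambda$ and holds for real $\lambda$.

The construction can therefore be repeated, with the same angle $\theta_0$. Take $\rho=ch$, and define inductively, for $j\geq0$,
$$a^{\pm(j+1)}=\cS_{e^{\pm i\theta_0}/4}\,a^{\pm j}.$$
For $j\in\mathbb Z$, the sequence $a^j$ is a $\sigma_j$-solution with $\sigma_j=\sigma_04^{-|j|}e^{ij\theta_0}$. Its norm in $\cX_{\rho/6^{|j|}}$ is at most $e^{C_j/h^3}$. By \eqref{smallangle}, the function $\sigma\mapsto\cS_{\sigma/\sigma_j}a^j$ is holomorphic for $|\arg\sigma-j\theta_0|<2\theta_0$ and $0<|\sigma|<|\sigma_j|/3$.

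For $j\geq0$, the functions with indices $j$ and $j+1$ both equal $\cS_\tau a^{j+1}$ at $\sigma=\tau\sigma_{j+1}$, $0<\tau<1/3$. They therefore agree on their common domain. The same holds for negative indices. We glue their restrictions to the sectors $|\arg\sigma-j\theta_0|<\theta_0$, for $|j|\leq N$, where $N\theta_0\geq\Theta$. The component $k=0$ is the required extension, with $\sigma_\Theta=\sigma_04^{-N}/3$. The bound follows from \eqref{smallangle}.
\end{proof}

\section{Proof of null-controllability and observability}\label{secproof}

We keep the notation $f(t)=e^{-tP}f_0$, with $\|f_0\|\leq1$. In the collar, set $p_h=(p^2+h^4)^{1/2}$. For a large constant $M$, we split the set $\{|v|\leq20/h\}$ into the boundary layer and its complement:
$$\cB_h=\{|v|\leq20/h,\ r<r_*,\ Mr\leq h^3p_h^3\},\qquad\cG_h=\{|v|\leq20/h\}\setminus\cB_h .$$

\subsection{Dissipation estimate in the boundary layer}

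\begin{proposition}\label{dissip}
There are $M,c_2>0$ such that, for small $h$,
$$\|f(4h)\|\leq e^{-c_2/h^3}+e^{1/h^3}\sup_{2h\leq t\leq4h}\|f(t)\|_{L^2(\cG_h)} .$$
\end{proposition}

\begin{proof}
In this proof, $C$ is independent of $M$. We use a truncated version of the crossing time $r/p$:
$$\phi_0=h^{-4}\,\frac{rp}{p_h^2}\;\zeta\Big(\frac{Mr}{h^3p_h^3}\Big)\,\zeta\Big(\frac{h|v|}{20}\Big).$$
On its support, $hp_h\leq41$ and $r\leq2h^3p_h^3/M$. For large $M$, this support lies in $\{r\leq r_*/2\}$, and $\phi_0$ extends smoothly by zero outside the collar. Moreover,
\begin{equation}\label{supphi}
|\phi_0|\leq h^{-4}r/p_h\leq Ch^{-3}/M,
\end{equation}
and the first derivatives of $\phi_0$ are bounded by a power of $1/h$.

On $\cB_h$, the two cutoffs equal $1$. There we have
\begin{gather*}
|\nabla_v\phi_0|=|\partial_p\phi_0|\leq h^{-4}r/p_h^2\leq Ch^{-2}/M,\\
v\cdot\nabla_x\phi_0=h^{-4}p^2/p_h^2+\partial_p\phi_0\,\nabla^2r(v,v),
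\end{gather*}
and $|v|+|b|\leq C/h$. Let $\Pi=p^2/p_h^2$ in the collar and $\Pi=1$ outside. We obtain, for some $L>0$ and small $h$,
$$q_{\phi_0}\geq h^{-4}(\Pi-C/M)-h^{-L}\un_{\cO\setminus\cB_h}\quad\text{on }\cO .$$

On the real line, $\int|u|^2\leq C\int\big(|u'|^2+\frac{y^2}{1+y^2}|u|^2\big)dy$. We apply this in the normal velocity, with $p=h^2y$. It gives a constant $c_0>0$, independent of $M$, such that
$$\int_{\cO}\big(A\nabla_vg\cdot\nabla_v\bar g+h^{-4}\Pi|g|^2\big)\geq2c_0h^{-4}\|g\|^2 .$$
Take $M$ so large that $C/M\leq c_0$. The inequality \eqref{davies} on $[2h,4h]$, with $\phi=\phi_0+c_0h^{-4}(4h-t)$, then gives
$$\|f(4h)\|^2\leq e^{4\sup|\phi_0|}\Big(e^{-4c_0/h^3}+2h^{-L}\int_{2h}^{4h}\|f(t)\|^2_{L^2(\cO\setminus\cB_h)}dt\Big).$$
The set $\cO\setminus\cB_h$ is the union of $\cG_h$ and $\{|v|>20/h\}$, and the latter is handled by \eqref{decay}. By \eqref{supphi}, we may increase $M$ so that $\sup|\phi_0|\leq\frac14\min(c_0,c_1,1)h^{-3}$. The result follows.
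\end{proof}

The constant $M$ is now fixed.

\subsection{Propagation of smallness}

We use two classical tools. The first one is due to Vessella \cite{Ve}, see also \cite[Theorem~4]{AEWZ}. Let $F$ be real-analytic in a ball $B_{2\ell}\subset\R^N$, with $|\partial^\alpha F|\leq K|\alpha|!(\rho\ell)^{-|\alpha|}$ for some $0<\rho\leq1$. Let $E\subset B_\ell$ be measurable with $|E|\geq\gamma|B_\ell|$. Then
\begin{equation}\label{vessella}
\sup_{B_\ell}|F|\leq C\Big(\frac1{|E|}\int_E|F|\Big)^\theta K^{1-\theta},
\end{equation}
where $C>0$ and $\theta\in(0,1)$ depend only on $N$, $\rho$ and $\gamma$.

The second one is the two-constants theorem. Let $F$ be holomorphic on a plane domain, with values in a Hilbert space. Assume that $\|F\|\leq K$ everywhere, and that $\|F\|\leq K\iota$ on a segment $I$, with $\iota\leq1$. Then $\|F(z)\|\leq K\iota^{\varpi(z)}$, where $\varpi$ is the harmonic measure of $I$. We need two lower bounds on $\varpi$.

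\begin{itemize}
\item[(a)] For the disc $|z|<2\ell$ and $I=[-\ell_0,\ell_0]$ with $\ell_0\leq\ell$, we have $\varpi\geq\log2/\log(4\ell/\ell_0)$ on $[-\ell,\ell]$. Indeed, the disc contains the ellipse with foci $\pm\ell_0$ and major semi-axis $2\ell$, in which the harmonic measure is $1-\re\operatorname{arcosh}(z/\ell_0)/\operatorname{arcosh}(2\ell/\ell_0)$.
\item[(b)] For the sector of Proposition~\ref{ext}\,(iii) and $I=[\sigma_\Theta/4,\sigma_\Theta/2]$, we have $\varpi(\sigma)\geq c\,\sigma^{\pi/(2\Theta)}$ for $0<\sigma\leq\sigma_\Theta/2$. Indeed, $\sigma\mapsto\sigma^{\pi/(2\Theta)}$ maps the sector onto a half-disc, and Hopf's lemma applies at the origin.
\end{itemize}

\begin{proposition}\label{propag}
Let $\cK\subset\cO$ be compact and $\gamma,\kappa>0$. There is $C>0$ such that the following holds for small $h$. If $E\subset[2h,4h]\times\cK$ is measurable with $|E|\geq\gamma h$, and if $\cI=\int_E|f|\leq1$, then
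$$\sup_{2h\leq t\leq4h}\|f(t)\|_{L^2(\cG_h)}\leq e^{C/h^3}\,\cI^{\,h^\kappa}.$$
\end{proposition}

\begin{proof}
We say that a quantity is \emph{$\theta$-small} if it is at most $e^{C/h^3}\cI^\theta$. A sum of $O(h^{-C})$ uniformly $\theta$-small quantities is $\theta$-small. All the estimates below are uniform in $t\in[2h,4h]$.

\smallskip\noindent\emph{Step 1: The interior.}
Let $\cK'\subset\Omega$ be compact and $R\geq1$. We claim that $|f|$ is $c/|\log h|$-small on $\cK'\times\{|v|\leq R/h\}$.

In the variables $(t/h,x,v)$, the set $E$ has measure at least $\gamma$ and lies in a fixed compact set. By Proposition~\ref{ext}\,(i), the real and imaginary parts of $f$ satisfy the hypothesis of \eqref{vessella} on small balls of fixed radius, with $K=e^{C/h^3}$. One of these balls contains a fixed proportion of $E$. We apply \eqref{vessella} in this ball, and then along chains of overlapping balls. Since $\Omega$ is connected, chains of bounded length reach every point of $[2,4]\times\cK'\times\{|v|\leq1\}$. Thus $|f|$ is $c$-small on this set.

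Now apply (a), with $\ell_0=1$ and $\ell=R/h$, to $\xi\mapsto f(t,x,\xi e)$, where $e$ is any real unit vector. This proves the claim.

\smallskip\noindent\emph{Step 2: Approach to the wall.}
Choose $\Theta$ such that $3\pi/(2\Theta)\leq\kappa/2$, and let $R=M^{1/3}+3$. In a boundary chart, with $e_d=(0,\dots,0,1)$, set
$$B_\sigma=\{|x-\sigma^3e_d/2|<\sigma^3/4\},\qquad Q_\sigma=B_\sigma\times\{|v|<\sigma R/h\}.$$
The function $F(\sigma)=\sigma^{2d}\cS_\sigma f(t)$, with values in $L^2(Q_1)$, satisfies $\|F(\sigma)\|=\|f(t)\|_{L^2(Q_\sigma)}$ for real $\sigma$.

For $\sigma\in[\sigma_\Theta/4,\sigma_\Theta/2]$, the balls $B_\sigma$ correspond to a compact subset of $\Omega$ which depends neither on $h$ nor on the chart. By Step~1, $\|F(\sigma)\|$ is $c/|\log h|$-small on this segment. By Proposition~\ref{ext}\,(iii) and (b), it follows that $\|f(t)\|_{L^2(Q_\sigma)}$ is $ch^{\kappa/2}/|\log h|$-small whenever
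\begin{equation}\label{range}
h^3M^{-1/3}\leq\sigma\leq\sigma_\Theta/2 .
\end{equation}

\smallskip\noindent\emph{Step 3: Tangential velocities.}
This step is void if $d=1$. Write $v=(w,p)$ in the chart. Let $R'\geq R$ be such that the velocities of $\cG_h$ satisfy $|w|\leq R'/h$ in all boundary charts. For $\sigma$ as in \eqref{range}, set
$$Q'_\sigma=B_\sigma\times\{|w|\leq\sigma/h,\ |p|\leq M^{1/3}\sigma/h\}.$$
Let $e$ be a tangential unit vector. The translate of $Q_\sigma'$ by $\xi e$ in velocity lies in $Q_\sigma$ when $\xi$ is real and $|\xi|\leq\sigma/h$.

By Proposition~\ref{ext}\,(ii), we may apply (a) to $\xi\mapsto f(t,x,v+\xi e)\in L^2(Q'_\sigma)$, with $\ell_0=\sigma/h$ and $\ell=R'/h$. Note that $\log(4\ell/\ell_0)\leq C|\log h|$. We then cover $\{|w|\leq R'/h\}$ by $O(h^{-C})$ translates of $\{|w|\leq\sigma/h\}$. We conclude that the $L^2$ norm of $f(t)$ on
\begin{equation}\label{box}
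B_\sigma\times\{|w|\leq R'/h,\ |p|\leq M^{1/3}\sigma/h\}
\end{equation}
is $ch^{\kappa/2}/|\log h|^2$-small.

\smallskip\noindent\emph{Step 4: Covering.}
Let $r_1=\min(\sigma_\Theta^3/16,r_*/2)$. The part of $\cG_h$ where $r\geq r_1$ is handled by Step~1. On the remaining part, the definition of $\cG_h$ gives
$$r>h^9/M,\qquad|p|\leq(Mr)^{1/3}/h .$$
Every point with $h^9/M\leq r\leq r_1$ is the center of the ball $B_\sigma$ with $\sigma^3=2r$, in the chart centered at its projection on the wall. This value of $\sigma$ satisfies \eqref{range}, and $O(h^{-C})$ such balls cover the region $\{h^9/M\leq r\leq r_1\}$. On $B_\sigma$ we have $r<\sigma^3$, so the corresponding sets \eqref{box} cover the remaining part of $\cG_h$. Finally, $ch^{\kappa/2}/|\log h|^2\geq h^\kappa$ for small $h$.
\end{proof}

\subsection{Proof of Theorems~\ref{thmobs} and~\ref{thmcontrol}}\label{secend}

We check \eqref{onestep} for $\mathcal T(t)=e^{-tP}$ and any compact set $\cK\subset\cO$. Let $\|f_0\|=1$ and $\cI=\int_E|f|$. If $\cI\geq\exp(-h^{-3-\kappa})$, the inequality holds because $\|f(4h)\|\leq1$. Otherwise, Proposition~\ref{dissip} and Proposition~\ref{propag}, applied with $\kappa/2$, give for small $h$
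$$\|f(4h)\|\leq e^{-c_2/h^3}+\exp\big((C+1)h^{-3}-h^{-3-\kappa/2}\big)\leq e^{-c_2/(2h^3)} .$$
Thus Theorem~\ref{iter} applies. Any set of positive measure contains a compact set of positive measure, so Theorem~\ref{thmobs} follows.

To prove Theorem~\ref{thmcontrol}, let $|\cC|>0$. We may assume that $\cC$ is compact. By Theorem~\ref{thmobs} for $P^\sharp$,
$$\|(e^{-TP})^*g\|\leq C\int_{\cC}|(e^{-(T-t)P})^*g|,\qquad g\in L^2(\cO).$$
By the Hahn-Banach theorem in $L^1(\cC)$, for every $f_0$ there is $u\in L^\infty(\cC)$ such that
$$\int_{\cC}u\,\overline{(e^{-(T-t)P})^*g}=-(e^{-TP}f_0,g)\quad\text{for all }g.$$
By the Duhamel formula, this means that $f(T)=0$.

If $|\cC|=0$, null-controllability would mean that $e^{-tP}=0$ for $t\geq T$. But \eqref{timean} and the semigroup property show that solutions are analytic in $t>0$, with values in a weighted space. We would get $e^{-tP}=0$ for all $t>0$, which contradicts strong continuity. \qed

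\section{Proof of the estimates on the control cost}\label{seccost}

By duality, $C_T(\omega)$ is the best constant in
\begin{equation}\label{L2obs}
\|e^{-TP^\sharp}g\|\leq C_T(\omega)\,\|e^{-tP^\sharp}g\|_{L^2((0,T)\times\omega^\sharp)},
\end{equation}
where $\omega^\sharp$ is the image of $\omega$ under $v\mapsto-v$. The upper bound of Theorem~\ref{thmcost} follows from Section~\ref{secend}, from Theorem~\ref{iter} applied to a compact subset of $\omega^\sharp$ of positive measure, and from the Cauchy-Schwarz inequality.

For the lower bound, let $B=B(x_0,\ell)$. Let $\psi(X,W)$ be smooth, equal to $0$ for $|X|+|W|\leq\ell/2$ and to $1$ for $|X|+|W|\geq\ell$. For $0\leq t\leq T\leq1$, set
$$\phi=-\vartheta T^{-3}\psi(x-x_0-tv,Tv)+Lt .$$
Then $Y\phi=L$. Moreover, $|\nabla_v\phi|\leq C\vartheta T^{-2}$, and $\nabla_v\phi$ is supported in $|v|\leq\ell/T$. Hence $q_\phi\geq0$, for the operator $P^\sharp$, if we take $L=C(\vartheta^2T^{-4}+\vartheta T^{-3})$.

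Fix $g$ with $\|g\|=1$, supported in $|x-x_0|+|v|\leq\ell/2$. On this support $\phi(0)=0$. For $x\notin B$ we have $|x-x_0-tv|+T|v|\geq\ell$. Therefore $\phi\leq-\frac12\vartheta T^{-3}$ for $x\notin B$, if first $\vartheta$ and then $T$ are small. By \eqref{davies},
$$\|e^{-tP^\sharp}g\|_{L^2(\omega^\sharp)}\leq\exp(-\tfrac12\vartheta T^{-3}),\qquad0\leq t\leq T.$$
Since $\|e^{-TP^\sharp}g\|\to1$ as $T\to0$, the lower bound follows from \eqref{L2obs}. \qed

\section{Appendix}\label{app}

\subsection{Weak solutions}\label{appweak}

The first lemma is proved by renormalization, in the spirit of \cite{Mis}.

\begin{lemma}\label{energy}
Let $g$ be an absorbed solution of $Yg=G$, $g(0)=g_0\in L^2$, on $(0,S)\times D\times\R^d$, which vanishes for large $|v|$. Then $g$ is weakly continuous in time with values in $L^2$, and
$$\|g(s)\|_{L^2}^2\leq\|g_0\|_{L^2}^2+2\re\int_0^s\langle G,g\rangle .$$
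\end{lemma}

\begin{proof}
Real and imaginary parts can be treated separately, so we assume that $g$ is real. Let $\beta$ be smooth and compactly supported, with $0\leq\beta(y)\leq y^2$ and $\beta(y)=y^2$ near $0$. Let $\theta(x,v)$ be smooth and vanish near $\Sigma_D$. Mollification in $(x,v)$ and Friedrichs' commutator lemma show that $\theta g$ is continuous in time with values in $L^2$, and that
$$\int\theta\beta(g(s))=\int\theta\beta(g_0)+\int_0^s\!\!\int\beta(g)\,v\cdot\nabla_x\theta+\int_0^s\langle G,\theta\beta'(g)\rangle .$$

Let $r$ be the signed distance to $\partial D$, positive in $D$, and let $p=v\cdot\nabla r$. Take $\theta=1-\zeta(r/\tau)\zeta(p/\delta)$, with $\tau,\delta>0$ small. The function $v\cdot\nabla_x\theta$ is the sum of two terms. The first one is
$$-\frac p\tau\,\zeta'(r/\tau)\zeta(p/\delta)\leq C\frac\delta\tau\,\un_{\{r<2\tau,\ 0<p<2\delta\}} .$$
Since $\beta$ is bounded and nonnegative, its contribution is at most $C\delta^2$. The second one, like $\nabla_v\theta$, is $O(1/\delta)$ and supported in $\{r<2\tau\}$. Letting $\tau\to0$ and then $\delta\to0$, we obtain
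$$\int\beta(g(s))\leq\int\beta(g_0)+\int_0^s\langle G,\beta'(g)\rangle .$$
Finally, replace $\beta$ by $j^2\beta(\cdot/j)$ and let $j\to\infty$. Then $\beta'(g)\to2g$ in $L^2_{s,x}H^1_v$, which gives the inequality. Weak continuity follows from this bound and from the continuity of $\theta g$.
\end{proof}

We call \emph{test functions} the restrictions to $(0,S)\times D\times\R^d$ of the elements of $C_c^\infty((-\infty,S)\times(\R^{2d}\setminus\Sigma_D))$, or finite sequences of such functions.

\begin{lemma}\label{lions}
Let $\cH$ be a Hilbert space continuously embedded in $L^2$ and containing the test functions. Let $\mathfrak a$ be a sesquilinear form such that, for every test function $\varphi$, the form $\mathfrak a(\cdot,\varphi)$ is continuous on $\cH$ and $\re\mathfrak a(\varphi,\varphi)\geq c\|\varphi\|_{\cH}^2$. Then for all $G\in\cH'$ and $g_0\in L^2$, there is $g\in\cH$ such that
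$$-\iint g\,\overline{Y\varphi}+\mathfrak a(g,\varphi)=\langle G,\varphi\rangle+(g_0,\varphi(0))\quad\text{for all test functions }\varphi.$$
\end{lemma}

\begin{proof}
Test functions vanish on $\Sigma_D$, so $-\re\iint\varphi\,\overline{Y\varphi}\geq\frac12\|\varphi(0)\|_{L^2}^2$. The left-hand side is thus coercive on test functions for the squared norm $\|\varphi\|_{\cH}^2+\|\varphi(0)\|_{L^2}^2$, and the right-hand side is continuous for this norm. These are the hypotheses of Lions' variant of the Lax-Milgram theorem \cite[Chapter~III, Theorem~1.1]{Li}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{wp}]
Lemma~\ref{lions}, applied to $P+1$ in $\cH=L^2_{t,x}H^1_v$, gives existence, also with a source $G\in L^2_{t,x}H^{-1}_v$.

Apply Lemma~\ref{energy} to $\zeta(|v|/R)e^{-\phi}f$, and integrate the drift term by parts. Since $|b|\leq C(1+|v|)$, the terms containing derivatives of the cutoff are bounded by $C\int_{|v|>R}(|f|^2+|\nabla_vf|^2)$, which tends to zero. As $V\geq\frac12\dv_vb$, we obtain \eqref{davies} with $t_1=0$.

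The case $\phi=0$ gives uniqueness and contractivity. Uniqueness gives the semigroup property, hence \eqref{davies} for any $t_1$, as well as the Duhamel formula. A weakly continuous semigroup is strongly continuous. This proves (i) and (iii).

The same computation with a source gives
$$\Big\|\int_0^Te^{-(T-t)P}G(t)\,dt\Big\|\leq C_T\|G\|_{L^2_{t,x}H_v^{-1}},\qquad G\in L^2((0,T)\times\cO).$$
By duality, $g(t)=(e^{-tP})^*g_0$ satisfies $\nabla_vg\in L^2((0,T)\times\cO)$. Let $\varphi(x,v)$ be smooth and compactly supported, and vanish near $\{x\in\partial\Omega,\ v\cdot n\leq0\}$. It is a stationary absorbed solution with source $P\varphi$. The Duhamel formula then gives $\frac d{dt}(g(t),\varphi)=-(g(t),P\varphi)$. After the change $v\mapsto-v$, this says that $g$ is the absorbed solution for
$$P^\sharp=v\cdot\nabla_x-A:\nabla_v^2+b(x,-v)\cdot\nabla_v+V(x,-v)-\dv_vb .$$
This operator satisfies (H), which proves (ii).
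\end{proof}

\subsection{Lebeau-Robbiano method with polynomial time steps}\label{appiter}

\begin{proof}[Proof of Theorem~\ref{iter}]
Let $f(t)=\mathcal T(t)g$. By Fubini's theorem, there is $\gamma>0$ such that the set $J$ of times at which the section of $\cC$ has measure at least $\gamma$ has positive measure. Let $t_*\in(0,T)$ be a density point of $J$. Fix an integer $N\geq1$, use \eqref{onestep} with $\kappa=1/(N+2)$, and set
$$t_k=t_*+k^{-N},\qquad h_k=\tfrac14(t_k-t_{k+1})\asymp k^{-N-1}.$$

We call $k$ \emph{good} if $|J\cap(t_{k+1},t_k)|\geq3h_k$. In that case, the set $E_k=\cC\cap\{t_k-2h_k<t<t_k\}$ has measure at least $\gamma h_k$. For large good $k$, \eqref{onestep} gives
$$\|f(t_k)\|\leq e^{-c/h_k^3}\|f(t_{k+1})\|+\exp(h_k^{-3-\kappa})\int_{E_k}|f| .$$
For the other indices, we only use $\|f(t_k)\|\leq\|f(t_{k+1})\|$.

Each index in $[k/2,k)$ which is not good accounts for a subset of $(t_*,t_*+(k/2)^{-N})\setminus J$ of measure at least $c'k^{-N-1}$. By the density property, there are only $o(k)$ such indices. Hence, for large $k$,
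\begin{equation}\label{gain}
\sum_{k/2\leq j<k,\ j\text{ good}}h_j^{-3}\geq c'k^{3N+4}.
\end{equation}

Let $k_0$ be so large that $t_{k_0}\leq T$ and that the above estimates hold for $k\geq k_0$. We iterate them. The remainder tends to zero by \eqref{gain}, and we obtain
$$\|f(T)\|\leq\|f(t_{k_0})\|\leq\sum_{k\geq k_0,\ k\text{ good}}\exp\Big(h_k^{-3-\kappa}-c\sum_{k_0\leq j<k,\ j\text{ good}}h_j^{-3}\Big)\int_{E_k}|f| .$$
We have $h_k^{-3-\kappa}\leq Ck^{(N+1)(3+\kappa)}$ and $(N+1)(3+\kappa)<3N+4$. By \eqref{gain}, the exponent is at most $C$ for $k\geq2k_0$. For $k<2k_0$, it is at most $Ck_0^{3N+4}$. The sets $E_k$ are disjoint, so
$$\|f(T)\|\leq\exp(Ck_0^{3N+4})\int_{\cC}|f| .$$

If $\cC=(0,T)\times\omega$, we take $t_*=0$ and $\gamma=|\omega|$. All the indices with $t_k\leq T$ are then good, and for small $T$ we may take $k_0=\lceil T^{-1/N}\rceil$. The constant is at most $\exp(CT^{-3-4/N})$, with $C$ independent of $T$. Since $N$ is arbitrary, the proof is complete.
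\end{proof}

\end{document}
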